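\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Optimal embeddings into spaces of cotype $q$]
{Optimal embeddings of bounded geometry spaces into reflexive Banach
spaces of cotype $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best compression with which all metric spaces of bounded
geometry embed into Banach spaces of cotype $q$. It is $t^{1-2/q}$ for
$2<q<\infty$ and $\log t$ for $q=2$. These rates are attained in reflexive
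spaces and, for countable groups, by orbits of affine isometric actions.
The exponent $1-2/q$ cannot be improved even for a finitely generated
solvable group.
\end{abstract}

\maketitle

\section*{Introduction}

Coarse embeddings into Banach spaces (uniform embeddings, in Gromov's
terminology) owe much of their interest to Yu's proof of the coarse
Baum--Connes conjecture for bounded geometry spaces which embed into
Hilbert space \cite{yu}. A target meant to receive all bounded geometry
spaces must be far from Hilbertian, since Lafforgue's expanders embed into
no space of nontrivial type \cite{lafforgue}. Brown and Guentner \cite{bg}
showed that it can still be reflexive. They embedded every bounded geometry
space into an $\ell^2$-direct sum of spaces $\ell^{p_n}$ with
$p_n\to\infty$, and gave every countable group a proper affine isometric
action on such a sum.

These sums do not have finite cotype. Baudier and Lancien \cite{bl} proved
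that any space without finite cotype contains a bi-Lipschitz copy of every
locally finite metric space. Targets of finite cotype were found only very
recently, by Cheng and Liu \cite{cl}: for every metric space $(X,d)$ and
$0<\alpha<1$, the Lipschitz-free space over $(X,d^\alpha)$ has cotype $q$
for all $q>2/(1-\alpha)$.

Say that a map $\Phi$, Lipschitz for large distances, has
\emph{compression} $\rho$ if $\|\Phi(x)-\Phi(y)\|\ge\rho(d(x,y))$ whenever
$d(x,y)$ is large enough. For $q>2$ the theorem of Cheng and Liu gives
compression $t^\alpha$ in cotype $q$ for each $\alpha<1-2/q$. In the other
direction, the metric cotype inequality of Mendel and Naor \cite{mn}, as
improved by Giladi, Mendel and Naor \cite{gmn}, implies that no exponent
above $q/(q+1)$ works for all spaces. This leaves two questions. Can one
reach cotype $2$, the cotype of Hilbert space? And what is the best
compression in a given cotype? We answer both. For $t\ge1$ put
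\[
  \omega_2(t)=1+\log_2t,\qquad \omega_q(t)=t^{1-2/q}\quad(2<q<\infty),
\]
and put $\omega_q(t)=1$ for $0\le t\le1$.

\begin{theorem}\label{thm:main}
Let $2\le q<\infty$ and let $X$ be a metric space of bounded geometry.
There are a reflexive Banach space $\e$ of cotype $q$ and a map
$\Phi:X\to\e$ such that
\[
  \omega_q(d(x,y))\le\|\Phi(x)-\Phi(y)\|\le C_q\,\omega_q(d(x,y))
  \qquad\text{for all }x\ne y.
\]
The constant $C_q$ and the cotype constant of $\e$ depend only on $q$. The
space $\e$ is an $\ell^2$-direct sum of renormings of spaces
$\ell^{p_n}(X)$, with $1<p_n<2$.
\end{theorem}

Corollary~\ref{cor:all} provides one reflexive target for all locally
finite spaces, and nonreflexive targets for arbitrary metric spaces. For
every $q$ the rate is the best possible.

\begin{theorem}\label{thm:sharp}
Let $2\le q<\infty$ and let $\rho$ be a nondecreasing function with
$\limsup_{t\to\infty}\rho(t)/\omega_q(t)=\infty$. There is a metric space
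of bounded geometry, with integer distances, which admits no Lipschitz map
of compression $\rho$ into any Banach space of cotype $q$.
\end{theorem}

For groups the embedding can be made equivariant without loss, and finite
generation does not improve the exponent.

\begin{theorem}\label{thm:group}
\textup{(1)} Let $2\le q<\infty$ and let $\Gamma$ be a countable group
with a proper length function. Then $\Gamma$ acts by affine isometries on
a reflexive Banach space of cotype $q$ in such a way that
$\omega_q(|g|)\le\|g\cdot0\|\le C_q\,\omega_q(|g|)$ for all $g\ne e$.

\textup{(2)} There is a solvable group on four generators which, in its
word metric, admits no Lipschitz map of compression $t^\alpha$ into a
Banach space of cotype $q$, for any $2\le q<\infty$ and $\alpha>1-2/q$.
\end{theorem}

Thus the best compression for the class of finitely generated groups is
$t^{1-2/q+o(1)}$. We do not determine the factor $t^{o(1)}$ for that class.

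Cotype is proved by duality, using Riesz products as Cheng and Liu do. For
$q>2$ we combine them with a form of real interpolation to reach the
endpoint. For $q=2$ a different construction is needed, in which test
functions are sorted by the size of a tree on which they essentially live.
Section~\ref{sec:basic} contains the tools common to both cases. The
embedding is built in Section~\ref{sec:embed} and shown to be optimal in
Section~\ref{sec:sharp}. Groups are treated in Section~\ref{sec:group}.

\section{Notation, Definitions and Basic Lemmas}\label{sec:basic}

All vector spaces are real. We write $A\lesssim B$ if $A\le CB$ with $C$
depending only on $q$. On $\R^n$ the Euclidean norm is $|\cdot|$, and the
$\ell^1$ and $\ell^\infty$ norms are $|\cdot|_1$ and $|\cdot|_\infty$.

Let $\eps$ be uniformly distributed on $\Omega=\{\pm1\}^n$, and for vectors
$\mu_1,\dots,\mu_n$ write $\mu_\eps=\sum\eps_i\mu_i$. A seminorm has
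\emph{cotype $q$ with constant $C\ge1$} if, for all finite families,
\[
  \Bigl(\sum\|\mu_i\|^q\Bigr)^{1/q}\le C\bigl(\E\|\mu_\eps\|^2\bigr)^{1/2}.
\]
By Minkowski's inequality this property passes, with the same constant, to
$\ell^2$-direct sums and to quadratic averages of seminorms. We shall use
Kahane's inequality $(\E\|\mu_\eps\|^q)^{1/q}\lesssim\E\|\mu_\eps\|$
\cite[Chapter~4]{lt}.

A metric space $X$ is \emph{locally finite} if its balls are finite. It has
\emph{bounded geometry} if, for each $R$, the supremum $V(R)$ of the
cardinalities of its closed $R$-balls is finite. Replacing $d(x,y)$ by
$\max\{1,d(x,y)\}$ for $x\ne y$ preserves bounded geometry, the numbers
$\omega_q(d(x,y))$ and all isometries. In this section and the next we
therefore assume that $X$ has bounded geometry and that \emph{distinct
points are at distance at least $1$}. In particular
$\Lip\phi\le2\|\phi\|_\infty$ for every function $\phi$ on $X$.

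For $F:\Omega\to\R$ put $QF=(\E\,\eps_iF_\eps)_{i\le n}\in\R^n$. Bessel's
inequality gives $|QF|\le\|F\|_{L^2(\Omega)}$. A \emph{lift} of a map
$Z=(\phi_1,\dots,\phi_n):X\to\R^n$ is a family of functions
$F_\eps:X\to\R$ with $QF(x)=Z(x)$ for all $x$. Lifts yield cotype
inequalities through the identity
\begin{equation}\label{eq:dual}
  \sum_i\langle\mu_i,\phi_i\rangle=\E\langle\mu_\eps,F_\eps\rangle .
\end{equation}
The first lemma adapts the classical Riesz product, used for this purpose
in \cite[Lemma~2.3]{cl}, to vectors of all sizes.

\begin{lemma}\label{lem:riesz}
There is a (nonlinear) map $L:\R^n\to\R^\Omega$ such that $QLz=z$,
$\|Lz\|_\infty\le8|z|$, and
\[
  \|Lz-Lz'\|_\infty\le15|z-z'|_1,\qquad
  \|Lz-Lz'\|_{L^2(\Omega)}\le15|z-z'|.
\]
\end{lemma}

\begin{proof}
For $|z|\le1$ let $P(z)=\prod_j(1+\mathrm i\eps_jz_j)$. Then
$|P(z)|\le e^{1/2}<2$ and $Q\operatorname{Im}P(z)=z$. The derivative of $P$
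in the direction $v$ is
\[
  P(z)\sum_jv_j\,\frac{\mathrm i\eps_j+z_j}{1+z_j^2}.
\]
Its supremum norm is at most $2|v|_1$ and its $L^2$ norm is at most $3|v|$.
Put $L_kz=2^k\operatorname{Im}P(2^{-k}z)$ for $k\in\Z$. Define $L0=0$ and,
for $2^{k-1}\le|z|\le2^k$,
\[
  Lz=(1-\tau)L_kz+\tau L_{k+1}z,\qquad\tau=2^{1-k}|z|-1 .
\]
Then $L$ is continuous, $QLz=z$, and $\|Lz\|_\infty\le2^{k+2}\le8|z|$.
Differentiating $\tau$ contributes at most
$2^{1-k}|v|(2^{k+1}+2^{k+2})=12|v|$ to the derivative of $L$. Both
Lipschitz estimates follow by integration along segments.
\end{proof}

For $u:X\to[0,\infty)$ and $r\ge1$ let
$S_ru(x)=\inf_y\,(u(y)+d(x,y)/r)$. For real valued $u$ let
$S_ru=S_r(u_+)-S_r(u_-)$. Then $S_ru(x)$ lies between $0$ and $u(x)$, and
\begin{equation}\label{eq:reg}
  \Lip S_ru\le\frac2r,\qquad
  |u(x)-S_ru(x)|\le\sup_y\Bigl(|u(x)-u(y)|-\frac{d(x,y)}r\Bigr).
\end{equation}
Bounded geometry allows us to lift slowly varying maps to slowly varying
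functions.

\begin{lemma}\label{lem:smooth}
For each $r\ge1$ there is $r'\ge r$, independent of $n$, such that every
$Z:X\to\R^n$ with $|Z|\le1$ and $\Lip Z\le1/r'$ has a lift satisfying
$|F_\eps|\le72|Z|$ pointwise and $\Lip F_\eps\le18/r$. If $r=1$ one may
take $r'=1$.
\end{lemma}

\begin{proof}
Let $G=L\circ Z$. If $r=1$ take $F=G$. In general put
$G'_\eps=S_rG_\eps$ and $Z'=Q(G-G')$, so that $|Z'|\le8|Z|$. Since
$|G_\eps|\le8$, \eqref{eq:reg} gives
\[
  |G_\eps(x)-G'_\eps(x)|\le\sum_{y:\,d(x,y)\le16r}|G_\eps(x)-G_\eps(y)|.
\]
Taking $L^2(\Omega)$ norms, we get $|Z'|\le V(16r)\cdot15\cdot16r/r'$, which
is at most $1/r$ for large $r'$. The lift $F=G'+L\circ Z'$ then satisfies
$|F_\eps|\le8|Z|+64|Z|$ and $\Lip F_\eps\le2/r+16/r$.
\end{proof}

\section{Bounded Geometry Case: The Embedding}\label{sec:embed}

As in \cite{bg}, the embedding is a direct sum of pieces, each of which
uses an $\ell^p$ norm close to the supremum norm on balls of a given
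radius. Our pieces are described by the following proposition. Here $p'$
denotes the exponent conjugate to $p$.

\begin{proposition}\label{prop:piece}
Let $2\le q<\infty$ and $0<\eta\le1$. There is $r(\eta)\ge1$, with
$r(1)=1$, such that the following holds for every $R\ge r(\eta)$. For some
$8\le p<\infty$ there is an equivalent norm on $\ell^{p'}(X)$ which is
invariant under the isometries of $X$, has cotype $q$ with constant
$\lesssim1$, and satisfies, for $x\ne y$ and $D=d(x,y)$,
\begin{enumerate}
\item $\|\delta_x-\delta_y\|\lesssim\min\{\eta D,\omega_q(D),\omega_q(R)\}$;
\item $\|\delta_x-\delta_y\|\gtrsim\omega_q(D)$ if $r(\eta)\le D\le R$.
\end{enumerate}
\end{proposition}

We first fix the parameters. Let $s_0\ge0$ be the least integer with
$4^{-s_0/q}\le\eta$. Put $r_s=1$ for $s\ge s_0$. For $s=s_0-1,\dots,0$
choose $r_s\ge2r_{s+1}$ so that Lemma~\ref{lem:smooth} holds with
$(r,r')=(r_{s+1},r_s)$. As $r_s\ge2^{s_0-s}$ for all $s\ge0$,
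\begin{equation}\label{eq:eta}
  \sum_{s\ge0}4^{-s}r_s^{-2/q}\le2\eta .
\end{equation}
Set $r(\eta)=r_0^2$. Given $R\ge r(\eta)$, choose $p\ge8$ with
$V(2R)^{1/p}\le2$.

For $Z=(\phi_1,\dots,\phi_n):X\to\R^n$ let $\|Z\|_p$ be the $\ell^p$ norm
of $|Z|$, and put
\[
  \|Z\|_{(s)}=\max\{\|Z\|_p,\ r_s\Lip Z\}.
\]
Since $p\ge2$, we have $\|Z\|_p^2\le\sum\|\phi_i\|_p^2$ and
$\|Z\|_{(s)}^2\le\sum\|\phi_i\|_{(s)}^2$. By Lemma~\ref{lem:smooth} and
scaling, $Z$ has for each $s$ a lift with
\begin{equation}\label{eq:lift}
  |F_\eps|\le72|Z|,\qquad\|F_\eps\|_{(s+1)}\le72\|Z\|_{(s)} .
\end{equation}
Finally, if $r_0\le D=d(x,y)\le R$, the function
$\beta=(1-d(x,\cdot)/D)_+$ satisfies
\begin{equation}\label{eq:bump}
  \beta(x)-\beta(y)=1,\qquad\Lip\beta\le1/D,\qquad\|\beta\|_{(0)}\le2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:piece} for $q>2$]
For $\phi\in\ell^p(X)$ let $[\phi]=\max\{\Lip\phi,\|\phi\|_p/R\}$. For
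$\mu\in\ell^{p'}(X)$ define
\begin{gather*}
  H_s(\mu)=\sup_{\phi\in\ell^p(X)}
    \bigl(\langle\mu,\phi\rangle-\|\phi\|_{(s)}^2-[\phi]\bigr),\\
  M_s(\mu)=\Bigl(\int_0^\infty H_s(t\mu)\,\frac{dt}{t^{q+1}}\Bigr)^{1/q},
  \qquad\|\mu\|=\sum_{s\ge0}4^{-s}M_s(\mu).
\end{gather*}
(The definition of $M_s$ is a variant of the real interpolation method of
Lions and Peetre \cite{lp}.) From
$\|\phi\|_p\le\|\phi\|_{(s)}\le2r_0\|\phi\|_p$ and
$\|\phi\|_p/R\le[\phi]\le2\|\phi\|_p$ we obtain
\[
  \frac{(\|\mu\|_{p'}-2)_+^2}{16r_0^2}\le H_s(\mu)
  \le\frac{(\|\mu\|_{p'}-1/R)_+^2}{4}.
\]
As $q>2$, it follows that $M_s$ is finite and equivalent to
$\|\cdot\|_{p'}$, uniformly in $s$. It is a norm, because $M_s^q$ is
convex, even and homogeneous of degree $q$. So $\|\cdot\|$ is an equivalent
norm, and it is plainly invariant.

Let $Z=(\phi_1,\dots,\phi_n)$, $A=(\sum\|\phi_i\|_{(s)}^2)^{1/2}$ and
$B=\sum[\phi_i]$. The lift \eqref{eq:lift} has Lipschitz constants at most
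$72A/r_{s+1}$, and the lift $L\circ Z$ has Lipschitz constants at most
$15B$. Both satisfy $\|F_\eps\|_p\le72\|Z\|_p\le72\min\{A,RB\}$. The one
with the smaller Lipschitz bound therefore satisfies both
$\|F_\eps\|_{(s+1)}\le72A$ and $[F_\eps]\le72B$. Using \eqref{eq:dual}, and
testing $H_{s+1}$ against $F_\eps/72$, we find
\[
  \sum_i\langle\mu_i,\phi_i\rangle-A^2-B\le\E H_{s+1}(72\mu_\eps).
\]
Taking the supremum over the $\phi_i$ gives
$\sum_iH_s(\mu_i)\le\E H_{s+1}(72\mu_\eps)$. Apply this to the $t\mu_i$,
integrate, and use Kahane's inequality:
\[
  \Bigl(\sum_iM_s(\mu_i)^q\Bigr)^{1/q}\lesssim\E M_{s+1}(\mu_\eps).
\]
Summing with weights $4^{-s}$ proves the cotype inequality.

Now let $\mu=\delta_x-\delta_y$, $D'=\min\{D,R\}$ and
$\gamma=\min\{1,D/r_s\}$. Then $\langle\mu,\phi\rangle$ is at most
$2D'[\phi]$ and at most $2\gamma\|\phi\|_{(s)}$. Hence $H_s(t\mu)$ vanishes
for $t\le1/(2D')$ and never exceeds $\gamma^2t^2$. Thus
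\[
  M_s(\mu)\lesssim\gamma^{2/q}(D')^{1-2/q}
  \le\min\{\omega_q(D'),\,Dr_s^{-2/q}\},
\]
and (1) follows from \eqref{eq:eta}. If $r_0\le D\le R$, the function in
\eqref{eq:bump} has $[\beta]\le2/D$, so for $t\ge4/D$
\[
  H_0(t\mu)\ge\sup_{c\ge0}\,(ct-4c^2-2c/D)\ge t^2/64 .
\]
Integrating gives (2).
\end{proof}

The case $q=2$ needs some preparation. Let $d'=d/r_0$, and let $T$ be the
least positive integer with $2^Tr_0\ge R$. Then $2^Tr_0\le2R$ and
$T\le\omega_2(R)$. Let $\HH$ be the graph on $X\times\{0,1,2,\dots\}$ in
which $(x,k)$ is joined vertically to $(x,k+1)$, and horizontally to
$(y,k)$ whenever $d'(x,y)\le2^k$. This is the combinatorial horoball of
Groves and Manning \cite{gm}. For $\Psi:\HH\to\R^n$ let $\nabla\Psi$ be its
Lipschitz constant for the graph metric, and let $\Psi^0=\Psi(\cdot,0)$.
Going up, across and down shows that, for integers $\lambda\ge0$,
\begin{equation}\label{eq:horo}
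  |\Psi(x,k)-\Psi(y,k)|\le(2\lambda+1)\nabla\Psi
  \qquad\text{if }d'(x,y)\le2^{k+\lambda}.
\end{equation}

Let $j\ge0$ be an integer. A \emph{floor of order $j$} is a function
$h:X\to\{0,\dots,T\}$ such that, for all integers $k\ge0$,
\begin{enumerate}
\item[(a)] if $h(x)\le k$ and $d'(x,y)\le2^k$, then $h(y)\le k+1$;
\item[(b)] if $k<T$, a subset of $\{h\le k\}$ whose points have mutual
$d'$-distances greater than $2^{k+1}$ has at most $4^j$ elements.
\end{enumerate}
Put $P_h(x,k)=(x,\max\{k,h(x)\})$. By (a), the levels to which $P_h$ sends
the two ends of a horizontal edge differ by at most one. Hence $P_h$ is
$2$-Lipschitz on $\HH$. By (b), the set $\{h<T\}$ is covered by $4^j$ balls
of $d$-radius $2R$. By the choice of $p$,
\begin{equation}\label{eq:supp}
  \|u\|_p\le2^{1+j/4}\|u\|_\infty
  \qquad\text{if $u$ is supported in }\{h<T\}.
\end{equation}

A map $\Psi$ on $\HH$ \emph{has order $j$} if it vanishes on the levels
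$k\ge T$ and $\Psi=\Psi\circ P_h$ for some floor $h$ of order $j$. In that
case $\Psi^0$ is supported in $\{h<T\}$. Let $\K_j$ be the set of real
functions $\psi$ of order $j$ with $\nabla\psi\le1$, and for such $\psi$
put $\bar\psi=S_{r_0}\psi^0$. By \eqref{eq:horo},
$|\psi^0(x)-\psi^0(y)|\le3+2\log_2^+d'(x,y)$. Since
$3+2\log_2^+t-t\le4$ for $t\ge0$, \eqref{eq:reg} gives
\begin{equation}\label{eq:bar}
  |\bar\psi|\le|\psi^0|\le T,\qquad|\psi^0-\bar\psi|\le4,\qquad
  \Lip\bar\psi\le2/r_0 .
\end{equation}

We show first that a map of order $j$ can be lifted, up to a small error,
without raising its order. The underlying idea is Gromov's approximation of
hyperbolic spaces by trees \cite{gromov}.

\begin{lemma}\label{lem:tree}
If $\Psi:\HH\to\R^n$ has order $j$ and $\nabla\Psi\le1$, there are functions
$G_\eps\in\K_j$, $\eps\in\Omega$, such that
$\|\Psi^0-56\,Q\bar G\|_p\lesssim(j+1)2^{j/4}$.
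\end{lemma}

\begin{proof}
Let $h$ be a floor for $\Psi$ and put $\lambda=2j+2$. For $k<T$, call two
points of $\{h\le k\}$ equivalent if they are joined within this set by a
chain whose steps have $d'$-length at most $2^{k+1}$. Applying (b) to every
second point of a shortest chain shows that it has fewer than $2\cdot4^j$
steps. So each class has $d'$-diameter at most $2^{k+\lambda}$. Choose a
point in each class, and let $c_k(x)$ be the point chosen in the class
of $x$.

Define $v_k(x)=\Psi(c_k(x),k)$ for $h(x)\le k<T$, and $v_k(x)=0$ for
$k\ge T$. By \eqref{eq:horo}, $|v_k(x)-\Psi(x,k)|\le3\lambda$. Hence the
vectors
\[
  z_k(x)=\bigl(v_k(x)-v_{k+\lambda}(x)\bigr)/\lambda,\qquad k\ge h(x),
\]
have norm at most $7$. They vanish for $k\ge T$. Set
\[
  G(x,k)=\frac1{56}\sum_{l\ge\max\{k,h(x)\}}Lz_l(x).
\]
Each $G_\eps$ has order $j$, with floor $h$. Along a vertical edge the sum
changes by at most one term. The same holds along a horizontal edge from
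$(x,k)$ to $(y,k)$. Indeed, the lower limits of summation differ by at most
one, and $z_l(x)=z_l(y)$ for $l\ge\max\{k,h(x),h(y)\}$, because $x$ and $y$
are equivalent at all such levels below $T$. Each term is bounded by $56$,
so $G_\eps\in\K_j$.

By telescoping,
\[
  56\,QG^0(x)=\sum_{l\ge h(x)}z_l(x)
  =\frac1\lambda\sum_{l=h(x)}^{h(x)+\lambda-1}v_l(x).
\]
This is within $4\lambda$ of $\Psi(x,h(x))=\Psi^0(x)$. By \eqref{eq:bar},
the map $\Psi^0-56\,Q\bar G$ is bounded by $4\lambda+224$ and supported in
$\{h<T\}$. Now apply \eqref{eq:supp}.
\end{proof}

The members of $\K_j$ have unrelated floors, so a vector formed from many
of them need not have small order. It does, however, split into pieces of
increasing order and geometrically decreasing size. Indexing scales by mass
rather than by distance, as we do here, is in the spirit of measured
descent \cite{klmn}.

\begin{lemma}\label{lem:split}
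Let $\psi_1,\dots,\psi_n\in\K_j$, and let $a_i>0$ satisfy $\sum a_i^2=1$.
Then $\Psi=(a_i\psi_i)_{i\le n}$ is a finite sum
$12\sum_{l\ge0}2^{-l}\Psi_l$, where $\Psi_l$ has order $j+l$ and
$\nabla\Psi_l\le1$.
\end{lemma}

\begin{proof}
Let $h_i$ be a floor for $\psi_i$. Let $g_l(x)$ be the least $k$ for which
\[
  \sum_{i:\,h_i(x)\le k}a_i^2\ge4^{-l}.
\]
Then $T\ge g_0\ge g_1\ge\cdots$, and $g_l=\min_ih_i$ for large $l$. Each
$g_l$ inherits (a) from the $h_i$. If $k<T$ and $Y\subset\{g_l\le k\}$ has
mutual $d'$-distances greater than $2^{k+1}$, then
\[
  4^{-l}\,\#Y\le\sum_ia_i^2\,\#\bigl(Y\cap\{h_i\le k\}\bigr)\le4^j .
\]
So $g_l$ is a floor of order $j+l$.

Put $\Delta_0=\Psi\circ P_{g_0}$ and
$\Delta_l=\Psi\circ P_{g_l}-\Psi\circ P_{g_{l-1}}$ for $l\ge1$. Since
$P_{g_{l-1}}\circ P_{g_l}=P_{g_{l-1}}$, the map $\Delta_l$ has order $j+l$.
Observe that
\[
  \psi_i(P_{g_l}(x,k))=\psi_i(x,k)\qquad\text{whenever }g_l(x)\le h_i(x).
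\]
Consequently $\Psi=\sum\Delta_l$, and the sum is finite. Also, for $l\ge1$,
the $i$th coordinate of $\Delta_l(x,k)$ vanishes unless
$h_i(x)<g_{l-1}(x)$. The sum of $a_i^2$ over these $i$ is less than
$4^{1-l}$, by the minimality of $g_{l-1}(x)$. Along any edge the $i$th
coordinate changes by at most $4a_i$. Counting the coordinates which are
nonzero at either end, we get
\[
  \nabla\Delta_l\le4\,(2\cdot4^{1-l})^{1/2}\le12\cdot2^{-l}.
\]
Finally $\nabla\Delta_0\le2$. Take $\Psi_l=2^l\Delta_l/12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:piece} for $q=2$]
Let $\|\cdot\|_{(s)}^*$ be the norm on $\ell^{p'}(X)$ dual to
$\|\cdot\|_{(s)}$, and define
\[
  N_j(\mu)=\sup_{\psi\in\K_j}\langle\mu,\bar\psi\rangle,\qquad
  \|\mu\|=\sum_{s\ge0}4^{-s}\|\mu\|_{(s)}^*+\sum_{j\ge0}2^{-j/2}N_j(\mu).
\]
Each $N_j$ is a seminorm, and $N_j(\mu)\le2^{1+j/4}T\|\mu\|_{p'}$ by
\eqref{eq:supp} and \eqref{eq:bar}. So $\|\cdot\|$ is an equivalent
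invariant norm.

Fix $\mu_1,\dots,\mu_n$. From \eqref{eq:dual} and \eqref{eq:lift} we have
\begin{equation}\label{eq:cot1}
  \Bigl(\sum_i\bigl(\|\mu_i\|_{(s)}^*\bigr)^2\Bigr)^{1/2}
  \le72\,\E\|\mu_\eps\|_{(s+1)}^* .
\end{equation}
Next take $\psi_i$, $a_i$ and $\Psi_l$ as in Lemma~\ref{lem:split}. Let
$G_{l,\eps}\in\K_{j+l}$ be given by Lemma~\ref{lem:tree} for $\Psi_l$, and
consider the remainder
\[
  Z=(a_i\bar\psi_i)_{i\le n}-12\cdot56\sum_l2^{-l}Q\bar G_l .
\]
By \eqref{eq:bar}, $\Lip Z\lesssim1/r_0$. By \eqref{eq:supp},
\eqref{eq:bar} and the two lemmas,
\[
  \|Z\|_p\lesssim2^{j/4}+\sum_l2^{-l}(j+l+1)2^{(j+l)/4}
  \lesssim(j+1)2^{j/4}.
\]
Thus \eqref{eq:lift} gives a lift of $Z$ with
$\|F_\eps\|_{(1)}\lesssim(j+1)2^{j/4}$. Adding
$12\cdot56\sum_l2^{-l}\bar G_l$ to it produces a lift of
$(a_i\bar\psi_i)_{i\le n}$. Insert this in \eqref{eq:dual} and take the
supremum over the $a_i$ and $\psi_i$:
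\begin{equation}\label{eq:cot2}
  \Bigl(\sum_iN_j(\mu_i)^2\Bigr)^{1/2}\lesssim
  (j+1)2^{j/4}\,\E\|\mu_\eps\|_{(1)}^*
  +\sum_{l\ge0}2^{-l}\,\E N_{j+l}(\mu_\eps).
\end{equation}
Sum \eqref{eq:cot1} with weights $4^{-s}$ and \eqref{eq:cot2} with weights
$2^{-j/2}$. Since $\sum_j(j+1)2^{-j/4}<\infty$ and
$\sum_{j+l=m}2^{-j/2-l}\le4\cdot2^{-m/2}$, the result is
$(\sum\|\mu_i\|^2)^{1/2}\lesssim\E\|\mu_\eps\|$. This proves cotype $2$.

For $\mu=\delta_x-\delta_y$ we have $\|\mu\|_{(s)}^*\le\min\{2,D/r_s\}$
and, by \eqref{eq:horo} and \eqref{eq:bar},
\[
  N_j(\mu)\le\min\{2D/r_0,\ 11+2\log_2D,\ 2T\}.
\]
Together with \eqref{eq:eta} this gives (1).

Suppose now that $r_0^2\le D\le R$. By \eqref{eq:bump}, $\|\mu\|\ge1/2$.
The function $h(z)=\min\{T,\lceil\log_2^+d'(x,z)\rceil\}$ is a floor of
order $0$, because for $k<T$ the set $\{h\le k\}$ is the $d'$-ball of
radius $2^k$ about $x$. Hence $\psi(z,k)=(T-\max\{k,h(z)\})_+$ belongs to
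$\K_0$. As $\psi^0(x)-\psi^0(y)=h(y)\ge\log_2(D/r_0)$, \eqref{eq:bar} gives
$\|\mu\|\ge N_0(\mu)\ge\frac12\log_2D-8$. The two lower bounds together
prove (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta_1=1$ and $R_0=1$. For $n\ge1$ put $\eta_{n+1}=2^{-n}/R_{n-1}$, and
choose $R_n\ge r(\eta_{n+1})$ with $\omega_q(R_n)\ge2\omega_q(R_{n-1})$.
Note that $r(\eta_n)\le R_{n-1}\le R_n$. Let $\e_n$ be the space given by
Proposition~\ref{prop:piece} for $\eta_n$ and $R_n$. The $\ell^2$-direct
sum $\e=\bigoplus\e_n$ is reflexive and has cotype $q$ with constant
$\lesssim1$. Fix $x_0\in X$ and define
\[
  \Phi(x)=\bigoplus_{n\ge1}(\delta_x-\delta_{x_0}).
\]

Let $x\ne y$, and choose $m$ with $R_{m-1}\le D=d(x,y)\le R_m$. We estimate
the norm of $\delta_x-\delta_y$ in $\e_n$. For $n<m$ it is
$\lesssim\omega_q(R_n)\le2^{n-m+1}\omega_q(D)$. For $n=m$ and $n=m+1$ it is
$\lesssim\omega_q(D)$. For $n\ge m+2$ it is $\lesssim\eta_nD\le2^{1-n}$.
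Therefore $\Phi$ takes values in $\e$, and
$\|\Phi(x)-\Phi(y)\|\lesssim\omega_q(D)$. The summand $n=m$ gives the
reverse inequality. It remains to multiply $\Phi$ by a constant.
\end{proof}

\begin{corollary}\label{cor:all}
Let $2\le q<\infty$. For every metric space $(Y,d)$, the metric equal to
$\omega_q(d(x,y))$ for $x\ne y$ admits a bi-Lipschitz embedding into a
Banach space of cotype $q$. One separable reflexive space of cotype $q$
serves for all locally finite $Y$.
\end{corollary}

\begin{proof}
The formula defines a metric because $\omega_q$ is nondecreasing and
subadditive. For finite $Y$, Theorem~\ref{thm:main} provides a finite
dimensional target, with constants depending only on $q$. An ultraproduct
over the finite subsets of $Y$ containing a base point proves the first
assertion.

For the second, take the $\ell^2$-direct sum of these targets over the
countably many finite spaces with integer distances. Rounding distances up
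changes $\omega_q(d)$ by a factor of at most $2$, so all finite spaces,
with the new metric, embed into this sum with uniformly bounded distortion.
Now apply Ostrovskii's theorem \cite{ostrovskii}: a locally finite metric
space whose finite subsets embed into a Banach space with uniformly bounded
distortion admits a bi-Lipschitz embedding into that space.
\end{proof}

\section{Bounded Geometry Case: Optimality}\label{sec:sharp}

As in the theory of metric cotype \cite{mn,gmn}, the obstruction comes from
$\ell^\infty$ grids. One smooths a map by convolution and applies the
cotype inequality to its partial differences. The loss in that method is
the distance between the map and its smoothing. We shall control this
distance by the cotype inequality as well, one dyadic scale at a time.

For an integer $t\ge1$, let $\pi_t$ be the average of the uniform
probability measures on $\{0,t\}$ and on $\{0,1,\dots,t\}$. It gives mass
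at least $1/4$ to each endpoint and at least $1/(4t)$ to every point.

\begin{lemma}\label{lem:grid}
Let $n=t^2$ and let $Y=(Y_1,\dots,Y_n)$ have independent coordinates of law
$\pi_t$. Let $f$ map $\{0,\dots,t\}^n$ into a seminormed space, with
$\|f(y)-f(y')\|\le|y-y'|_\infty$, and put
\[
  v_i=\E[f(Y)\mid Y_i=t]-\E[f(Y)\mid Y_i=0].
\]
Then $\|\sum\eps_iv_i\|\le20t$ for every choice of signs.
\end{lemma}

\begin{proof}
By reflecting coordinates we may take all signs to be $+1$, and by the
Hahn--Banach theorem we may take $f$ real valued. Then
\[
  \sum_iv_i=\pi_t(0)^{-1}\,\E[f(Y)\xi],\qquad
  \xi=\sum_i\bigl(1_{\{Y_i=t\}}-1_{\{Y_i=0\}}\bigr).
\]
Since $\xi$ is symmetric in the coordinates, we may average over
permutations and assume that $f$ is symmetric too. As $\E\xi=0$ and
$\E\xi^2\le t^2$, it suffices to find a point $z$ with
$\|f(Y)-f(z)\|_{L^2}\le5$.

Let $U$ be the distribution function of $\pi_t$, let $\hat U$ be the
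empirical distribution function of $Y_1,\dots,Y_n$, and let
$\Delta=\|U-\hat U\|_\infty$. The Dvoretzky--Kiefer--Wolfowitz inequality
$\mathbb P(\Delta>x)\le2e^{-2nx^2}$ \cite{massart} gives
$\E\Delta^2\le1/n$. Put $z_i=\min\{s:U(s)\ge i/n\}$. The nondecreasing
rearrangement of $Y$ is given by $Y_i^*=\min\{s:\hat U(s)\ge i/n\}$. If
$Y_i^*>z_i$, then
\[
  \hat U(Y_i^*-1)<\frac in\le U(z_i)\le U(Y_i^*-1)-\frac{Y_i^*-1-z_i}{4t}.
\]
If $Y_i^*<z_i$, then
\[
  \hat U(Y_i^*)\ge\frac in>U(z_i-1)\ge U(Y_i^*)+\frac{z_i-1-Y_i^*}{4t}.
\]
Thus $|f(Y)-f(z)|\le|Y^*-z|_\infty\le1+4t\Delta$, and the right side has
$L^2$ norm at most $5$.
\end{proof}

For a group $G$, let $\R_0[G]$ be the space of finitely supported signed
measures on $G$ of total mass zero.

\begin{proposition}\label{prop:grid}
Let $k\ge0$ and $N=2^{k(k+1)}$. Consider a translation invariant seminorm
on $\R_0[\Z^N]$ which has cotype $q$ with constant $C$, and write
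$\sigma(w)=\|\delta_w-\delta_0\|$. Then, for every integer $b\ge1$,
\[
  \min_{i\le N}\sigma(2^kb\,e_i)\lesssim
  C\,\omega_q(2^k)\max_{|w|_\infty\le b}\sigma(w).
\]
\end{proposition}

\begin{proof}
Taking the quadratic average of the seminorm over all permutations of the
coordinates does not decrease the left side or increase the right side. So
we assume that it is permutation invariant. Let $B$ be the maximum on the
right, and let $\theta=1-2/q$. All probability measures below are finitely
supported, and convolution with such a measure is a contraction. For
$M\le N$ identify $\Z^M$ with the first $M$ coordinates, and let $\PP(t,M)$
be the set of probability measures on $\{w\in\Z^M:|w|_\infty\le tb\}$.

We claim that if $t\ge1$ is an integer, $t^2M\le N$ and $\mu\in\PP(t,M)$,
then there is $\nu\in\PP(t,t^2M)$ with
\begin{equation}\label{eq:claim}
  \int\|(\delta_w-\delta_0)*\nu\|\,d\mu(w)\le20\,CB\,t^\theta .
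\end{equation}
Split the first $t^2M$ coordinates into $n=t^2$ consecutive blocks of
length $M$. Let $W_1,\dots,W_n$ be independent, with $W_i$ distributed as a
copy of $\mu$ in the $i$th block. Let $Y$ be as in Lemma~\ref{lem:grid} and
independent of the $W_i$. For fixed $W_1,\dots,W_n$ the map
\[
  f(y)=\delta_{\sum_i\lfloor y_iW_i/t\rfloor}-\delta_0
\]
is $B$-Lipschitz on $\{0,\dots,t\}^n$, since the blocks are disjoint.
(Integer parts are taken coordinatewise.) For this map
$v_i=(\delta_{W_i}-\delta_0)*\nu_i$, where $\nu_i$ is the law of
$\sum_{j\ne i}\lfloor Y_jW_j/t\rfloor$ with the $W_j$ fixed.
Lemma~\ref{lem:grid} and the cotype inequality give
\[
  \frac1n\sum_i\|v_i\|\le n^{-1/q}\Bigl(\sum_i\|v_i\|^q\Bigr)^{1/q}
  \le20\,CB\,t^\theta .
\]
By permutation invariance all the $\|v_i\|$ have the same expectation. By
convexity, the expectation of $\|v_1\|$ does not increase when the average
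over $W_2,\dots,W_n$ is moved inside the seminorm. This proves
\eqref{eq:claim} with $\nu=\E\nu_1$.

For a probability measure $\mu$ put
$\kappa(\mu)=\inf_{\nu'}\|\mu*\nu'-\delta_0\|$, where $\nu'$ ranges over
probability measures on $\Z^N$. The identities
\begin{align*}
  \mu*\nu*\nu'-\delta_0&=(\nu*\nu'-\delta_0)+(\mu-\delta_0)*\nu*\nu',\\
  \delta_w-\delta_0&=(\delta_w-\delta_0)*(\delta_0-\nu*\nu')
     +(\delta_w-\delta_0)*\nu*\nu'
\end{align*}
show that, for every probability measure $\nu$,
\begin{align}
  \kappa(\mu)&\le\kappa(\nu)+\int\|(\delta_w-\delta_0)*\nu\|\,d\mu(w),
     \label{eq:k1}\\
  \sigma(w)&\le2\kappa(\nu)+\|(\delta_w-\delta_0)*\nu\|.\label{eq:k2}
\end{align}

For $0\le j\le k$ let $M_j=4^{j+(j+1)+\dots+k}$, so that $M_0=N$. Let
$\kappa_j$ be the supremum of $\kappa$ on $\PP(2^j,M_j)$. Clearly
$\kappa_0\le B$. Let $j<k$ and $\mu\in\PP(2^{j+1},M_{j+1})$. The average of
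the images of $\mu$ under $w\mapsto\lfloor w/2\rfloor$ and
$w\mapsto\lceil w/2\rceil$ lies in $\PP(2^j,M_{j+1})$. Apply
\eqref{eq:claim} to this average to obtain $\nu\in\PP(2^j,M_j)$. The
function $w\mapsto\|(\delta_w-\delta_0)*\nu\|$ is subadditive and
$w=\lfloor w/2\rfloor+\lceil w/2\rceil$, so \eqref{eq:k1} gives
\[
  \kappa_{j+1}\le\kappa_j+40\,CB\,2^{j\theta}.
\]
Finally apply \eqref{eq:claim} to the point mass at $2^kb\,e_1$, which lies
in $\PP(2^k,1)$. By \eqref{eq:k2},
\[
  \sigma(2^kb\,e_1)\le2\kappa_k+20\,CB\,2^{k\theta}
  \lesssim CB\sum_{j=0}^k2^{j\theta}\lesssim CB\,\omega_q(2^k).\qedhere
\]
\end{proof}

Invariant seminorms are obtained by the usual averaging. Let $G$ be an
amenable group with a right invariant mean $\mathfrak m$. Let $f:G\to\e$ be
such that $g\mapsto f(gh)-f(g)$ is bounded for each $h$. Then
\begin{equation}\label{eq:mean}
  \|\mu\|^2=\mathfrak m\Bigl(g\mapsto\Bigl\|\sum_h\mu(h)f(gh)\Bigr\|^2\Bigr)
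\end{equation}
defines a left invariant seminorm on $\R_0[G]$. Its cotype $q$ constant is
at most that of $\e$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $j\ge1$ choose $t_j\ge j$ with $\rho(t_j)\ge j^2\omega_q(t_j)$, and an
integer $k_j$ with $t_j\le2^{k_j}<2t_j$. Let $N_j=2^{k_j(k_j+1)}$, and let
$X_j$ be the torus $(\Z/2^{k_j+1}\Z)^{N_j}$ with $j$ times its
$\ell^\infty$ metric. Let $X$ be the disjoint union of the $X_j$, where for
$i\ne j$ points of $X_i$ and $X_j$ are at distance
$\operatorname{diam}X_i+\operatorname{diam}X_j$. A ball of radius $R$ is
either a single point or a subset of the finite set $\bigcup_{j\le R}X_j$.
Hence $X$ has bounded geometry.

Suppose that $\Phi:X\to\e$ is $K$-Lipschitz with compression $\rho$, and
that $\e$ has cotype $q$ with constant $C$. Regard $\Phi|_{X_j}$ as a
periodic map on $\Z^{N_j}$, and apply Proposition~\ref{prop:grid} with
$b=1$ to the seminorm \eqref{eq:mean}. For large $j$ we obtain
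\[
  j^2\omega_q(t_j)\le\rho(j2^{k_j})\lesssim C\,\omega_q(2^{k_j})\,Kj
  \lesssim CKj\,\omega_q(t_j),
\]
which is impossible.
\end{proof}

The same argument, applied to $\Z^N\subset c_0$, shows that every coarse
embedding of $c_0$ into a space of cotype $q$ has compression
$O(\omega_q)$. By Corollary~\ref{cor:all} this rate is attained.

By contrast, the space in Theorem~\ref{thm:sharp} has to depend on $\rho$.
Indeed, multiply the $n$th summand in the proof of Theorem~\ref{thm:main}
by $n$. The resulting map is Lipschitz, because $\sum n^2\eta_n^2<\infty$,
and its compression exceeds $\omega_q$ by an unbounded factor which depends
on $X$.

\section{Discrete Group Case}\label{sec:group}

The first part of Theorem~\ref{thm:group} comes from the invariance of our
norms. For the second we produce $\ell^\infty$ grids from products of
dihedral groups, a device used by Brieussel and Zheng \cite{bz} in their
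study of $L^p$ compression. Solvable groups with $L^p$ compression exponent
zero were first constructed by Austin \cite{austin}.

\begin{proof}[Proof of Theorem~\ref{thm:group}]
(1) With the metric $d(g,h)=|g^{-1}h|$ the group $\Gamma$ has bounded
geometry. Carry out the proof of Theorem~\ref{thm:main} with $X=\Gamma$ and
$x_0=e$. Left translation is isometric on each $\e_n$, so it defines an
isometric representation $\lambda$ on $\e$. Since
$\delta_{gh}-\delta_e=\lambda_g(\delta_h-\delta_e)+(\delta_g-\delta_e)$,
the map $\Phi$ is a cocycle for $\lambda$. The required action is
$g\cdot v=\lambda_gv+\Phi(g)$.

(2) For an interval $I\subset\R$ define bijections $a_I$ and $c_I$ of
$\R\times\Z$ as follows. Both fix $(x,m)$ if $x\notin I$, while
\[
  a_I(x,m)=(x,m+1),\qquad c_I(x,m)=(x,-m)\qquad\text{if }x\in I.
\]
Let $\Gamma$ be generated by $a=a_{[0,1)}$, $c=c_{[0,1)}$, and the maps
$(x,m)\mapsto(x+1,m)$ and $(x,m)\mapsto(2x,m)$. It acts on the first
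coordinate through a metabelian group. The kernel of this action lies in a
product of infinite dihedral groups, so it is metabelian too. Thus $\Gamma$
is solvable, and in particular amenable. Each generator changes $|m|$ by at
most one, so $|a^t|=t$ for integers $t\ge0$.

Let $\Phi$ be a Lipschitz map from $\Gamma$ to a Banach space of cotype
$q$. Form the seminorm \eqref{eq:mean} and put
$\sigma(g)=\|\delta_g-\delta_e\|$. This function is symmetric and
subadditive. Write $s_j=\sigma(a^{2^j})$. If $\Phi$ has compression $\rho$,
then $\rho(2^j)\le s_j$ for large $j$. It therefore suffices to prove that
$s_j=O(2^{\alpha j})$ for every $\alpha>1-2/q$.

Fix $k\ge1$ and let $N=2^{k(k+1)}$. Divide $[0,1)$ into $N$ equal half-open
intervals $I_1,\dots,I_N$. They are dyadic, so $a_{I_i}$ and $c_{I_i}$ are
conjugates of $a$ and $c$ in $\Gamma$. The map
$w\mapsto a^w=\prod_ia_{I_i}^{w_i}$ embeds $\Z^N$ in $\Gamma$. Each
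$a^{e_i}$ is conjugate to $a$. So is each $a^\eps$ with
$\eps\in\{\pm1\}^N$, by a product of some of the $c_{I_i}$. Only finitely
many conjugating elements are involved. Hence there is a constant $K$,
depending on $k$, such that for all integers $t$
\[
  \sigma(a^t)\le\sigma(a^{te_i})+K,\qquad\sigma(a^{t\eps})\le\sigma(a^t)+K,
\]
and such that $\sigma(a^w)\le K$ whenever $|w|_\infty\le1$.

Every integer in $[-2^j,2^j]$ is within $1$ of a sum
$\sum_{0\le l<j}\pm2^l$. So every $w$ with $|w|_\infty\le2^j$ can be
written as $w'+\sum_{l<j}2^l\eps^{(l)}$, with $|w'|_\infty\le1$ and sign
vectors $\eps^{(l)}$. It follows that
$\sigma(a^w)\le\sum_{l<j}s_l+(j+1)K$. Proposition~\ref{prop:grid} with
$b=2^j$ now gives
\begin{equation}\label{eq:rec}
  s_{j+k}\le K+A\,\omega_q(2^k)\Bigl(\sum_{l<j}s_l+(j+1)K\Bigr),
  \qquad j\ge0,
\end{equation}
where $A$ is independent of $j$ and $k$.

Given $\alpha>1-2/q$, choose $k$ so large that
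$A\,\omega_q(2^k)/(2^\alpha-1)\le2^{\alpha k}/2$. Then choose $B$ so large
that $s_j\le B2^{\alpha j}$ for $j<k$ and
\[
  K+A\,\omega_q(2^k)(j+1)K\le B2^{\alpha(j+k)}/2\qquad\text{for all }j\ge0.
\]
By \eqref{eq:rec} and induction, $s_j\le B2^{\alpha j}$ for all $j$.
\end{proof}

\end{document}
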